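\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,allcolors=black]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\iu}{\mathrm{i}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\ch}{\mathsf c}
\newcommand{\sh}{\mathsf s}
\newcommand{\Ree}{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmG}{Theorem G}
\newtheorem*{thmR}{Theorem R}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Sobolev Growth for Hyperbolic Cubic NLS]
{Almost Exponential Sobolev Growth and Unbounded Amplitude for the Hyperbolic Cubic NLS on Irrational 2D Tori}
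\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the hyperbolic cubic Schr\"odinger equation, the envelope equation
for gravity waves on deep water, on a rectangular 2D torus. For \emph{every}
irrational aspect ratio we construct smooth, bounded, forward global solutions
that repeatedly send half of their mass to higher and higher frequencies. Along
a sequence of times, all their positive Sobolev norms exceed \emph{any prescribed
subexponential function}. No bounded solution grows faster than exponentially.
For almost every aspect ratio the data can be arbitrarily small in $C^\infty$,
and such data can also produce \emph{unbounded amplitude}. The solutions are
infinite chains of Akhmediev breathers, embedded along lattice directions close
to the null cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Problem and Main Results}
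\emph{Can a smooth periodic solution of the hyperbolic cubic NLS transfer its
mass to arbitrarily high frequencies, and how fast?}
This is the hyperbolic case of Bourgain's question on unbounded Sobolev orbits
\cite{Bou00}. Such a transfer was reported numerically by Martin and Yuen
\cite{MY80} in 1980, under the name of \emph{quasi-recurring energy leakage}.

The equation is
\begin{equation}\label{eq:HNLS}
 \iu\partial_tu+\partial_{x_1}^2u-\alpha^2\partial_{x_2}^2u+|u|^2u=0,
 \qquad x\in\T^2=(\R/2\pi\Z)^2,
\end{equation}
where $\alpha>0$ is the \emph{aspect ratio}. The opposite sign of the
nonlinearity reduces to \eqref{eq:HNLS}, with ratio $1/\alpha$, by conjugation,
exchange of the variables and scaling. The dispersion relation is the indefinite form
\[
 Q(\ell)=\ell_1^2-\alpha^2\ell_2^2,\qquad \ell\in\Z^2 .
\]
The mass $\sum_\ell|\widehat u(t,\ell)|^2$ is conserved. The energy is also
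conserved, but it has no sign.

If $\alpha$ is rational, then $Q(n)=0$ for some $n\ne0$. The known solutions
$f(n\cdot x)e^{\iu t|f(n\cdot x)|^2}$ then grow like $t^s$ in $H^s$ whenever $|f|$
is not constant. For irrational $\alpha$ there is no such $n$, and this is the
case we settle. The main results are summarized here and stated precisely in
Section~\ref{sec:main}.

\begin{thmG}[Almost Exponential Growth on Every Irrational Torus]
Let $\alpha$ be irrational and let $\omega(t)=o(t)$ as $t\to\infty$. There are a
bounded solution $u\in C^\infty([0,\infty)\times\T^2)$ of \eqref{eq:HNLS}, a
constant $c>0$ and times $t_j\to\infty$ such that
\[
 \|u(t_j)\|_{H^s}\ge c\,e^{s\omega(t_j)}\qquad\text{for all }s>0\text{ and all }j .
\]
At time $t_j$, at least half of the mass lies in two modes of frequency at least
$e^{\omega(t_j)}$. Between these times the solution returns close to a plane wave
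in $C^\infty$; see Theorem~\ref{thm:growth}.
\end{thmG}

\begin{thmR}[Rogue Waves of Unbounded Height from Small Data]
For almost every $\alpha$, the datum in Theorem~G can be taken in any
$C^\infty$ neighborhood of zero. Every such neighborhood also contains the datum
of a smooth forward global solution with the same Sobolev growth and with
\[
 \limsup_{t\to\infty}\|u(t)\|_{L^\infty}=\infty ;
\]
see Theorem~\ref{thm:rogue}.
\end{thmR}

Thus \eqref{eq:HNLS} has smooth unbounded Sobolev orbits on every rectangular
torus. The rate in Theorem~G is close to the best possible for bounded solutions.
Indeed, the product estimate
$\||u|^2u\|_{H^s}\lesssim\|u\|_{L^\infty}^2\|u\|_{H^s}$ shows that they satisfy
$\|u(t)\|_{H^s}\le e^{C_st}\|u(0)\|_{H^s}$. For data of any finite smoothness we
reach an exponential rate; see Remark~\ref{rem:finite}. We do not decide whether
an exponential rate occurs for $C^\infty$ data, or whether all smooth solutions
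are global.

\subsection{Background and Related Work}\leavevmode

\noindent\emph{Growth of Sobolev Norms.}
For the elliptic defocusing cubic NLS on $\T^2$, Colliander, Keel, Staffilani,
Takaoka and Tao \cite{CKSTT10} obtained growth by an arbitrarily large finite
factor. Guardia and Kaloshin \cite{GK15} estimated the time needed, and Giuliani
and Guardia \cite{GG22} treated almost every irrational torus. Hani \cite{Han14}
iterated such instabilities to get unbounded orbits for modified nonlinearities.
Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV15} found unbounded orbits on
$\R\times\T^d$, $d\ge2$, with a lower bound below every power of $t$.
On compact surfaces the elliptic defocusing equation obeys polynomial upper bounds
\cite{PTV17}, so Theorem~G has no counterpart there. The closest behavior
is that of the cubic Szeg\H{o} equation, for which G\'erard and Grellier
\cite{GG17} used complete integrability to prove superpolynomial growth
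alternating with returns.

\medskip\noindent\emph{The Hyperbolic Equation.}
Equation \eqref{eq:HNLS} goes back to Zakharov \cite{Zak68}. Saut and Wang
\cite{SW24} survey the known results and open questions, and the local theory on
the square torus is in \cite{Wan13}. Solutions depending on one linear form,
including the null solutions above, are studied in \cite{CF15}. Coppini and
Santini \cite{CS26} study the recurrence of nearly one-dimensional rogue waves in
multidimensional NLS equations. The mechanism proposed in \cite{MY80} is that the
instability region of a plane wave is unbounded in frequency. We know of no
earlier proof of an unbounded orbit of \eqref{eq:HNLS} for irrational $\alpha$,
or of superpolynomial growth for any $\alpha$.

\medskip\noindent\emph{Embedded Breathers.}
Our starting point is an idea of Xu and Li \cite{XL26}, who study large deviations
for the 1D quasi-periodic NLS. Using the Pell equation and Dirichlet approximation,
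they place an Akhmediev breather \cite{AEK87} on a long lattice vector whose
dispersion matches the nonlinearity. A logarithmic time before focusing, the
breather is so close to its background that polynomial Fourier weights do not
detect it. Nearby solutions then stay in a tube around it. We use these three
ingredients, with the null cone of $Q$ supplying the long vectors.

\subsection{Main Contributions}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=\medskipamount]
\item \emph{Infinitely Many Breathers in One Solution.}
In \cite{XL26}, each solution follows one breather for a finite time. We join
infinitely many breathers, in different directions, in one solution of a fixed
equation; see Propositions~\ref{prop:insert} and~\ref{prop:chain}. Integrability
is used only to write down the 1D building blocks.

\item \emph{Transmission through a Breather.}
We determine how a growing mode crosses a breather of much higher frequency. To
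leading order, it is multiplied by a coefficient whose zeros are eigenvalues of a
Dirac operator in the time variable; see Proposition~\ref{prop:trans}. In the Pell
case this coefficient vanishes, and we show that the next term does not; see
Proposition~\ref{prop:pell}.
\end{enumerate}

\subsection{Main Difficulties and Proof Strategy}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=\medskipamount]
\item \emph{Infinitely Many Unstable Directions.}
Between breathers, the solution must wait longer and longer near an unstable plane
wave. We therefore reverse time and integrate from infinity, as in \cite{Mer90}.
Each new breather is inserted at a time $-\Delta$ far before all the others. At
that time the other breathers are only \emph{seeds}, that is, growing modes of
size about $e^{-\Delta}$. They grow at almost the maximal rate, which is $1$ in our
units. Quadratic errors have size about $e^{-2\Delta}$ and are still small at time
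$0$. This comparison of rates is familiar from Grenier's work \cite{Gre00}.

\item \emph{Survival of the Seeds.}
The seeds must leave the new breather with prescribed amplitudes, so the
transmission map must be inverted. A polynomial loss in the frequency is
acceptable, because $\Delta$ is a large multiple of the logarithm of that frequency.
\end{enumerate}

\subsection{Organization of the Paper and Proof Routes}
Section~\ref{sec:setting} contains the function spaces and the tube estimate.
Section~\ref{sec:breathers} constructs the embedded breathers, and
Section~\ref{sec:trans} studies transmission. Section~\ref{sec:chain} builds the
infinite chain. Section~\ref{sec:main} chooses the lattice vectors. A chain of
simple breathers gives Theorem~G, and breathers of increasing order give Theorem~R.

\section{Functional Setting}\label{sec:setting}

\subsection{Normalization and Wiener Algebras}
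Fix an amplitude $a>0$ and put $q=Q/a^2$. Let $q(D)$ be the Fourier multiplier
with symbol $q(\ell)$. If $v$ solves
\begin{equation}\label{eq:v}
 \iu v_t-q(D)v+(|v|^2-1)v=0
\end{equation}
on $(-\infty,0]$, then
\begin{equation}\label{eq:reverse}
 u(t,x)=ae^{\iu a^2t}\,\overline{v(-a^2t,x)}
\end{equation}
solves \eqref{eq:HNLS} on $[0,\infty)$. For $\sigma,r\ge0$, set
\[
 \|f\|_\sigma=\sum_{\ell\in\Z^2}e^{\sigma|\ell|}|\widehat f(\ell)|,\qquad
 |f|_r=\sum_{\ell\in\Z^2}(1+|\ell|)^r|\widehat f(\ell)| .
\]
The first norm defines a Banach algebra $\cA_\sigma$, on which conjugation and
$e^{\iu tq(D)}$ are isometries. Hence \eqref{eq:v}, understood in Duhamel form, is
locally well posed in $\cA_\sigma$, and a solution continues as long as its norm
stays bounded. For $0<\sigma\le1$,
\begin{equation}\label{eq:norms}
 |f|_r\le C_r\sigma^{-r}\|f\|_\sigma .
\end{equation}
We write $\langle f\rangle$ for the spatial mean and
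$(f,g)=\Ree\langle f\bar g\rangle$.

\subsection{Linearization and Tube Stability}
The linearization of \eqref{eq:v} at a function $X$ is
\begin{equation}\label{eq:lin}
 w_t=\iu(1-q(D))w+\cV_Xw,\qquad
 \cV_Xw=2\iu(|X|^2-1)w+\iu X^2\bar w .
\end{equation}
For $X=1$ and $E=q(\ell)$, the pair
$(\widehat w(\ell),\overline{\widehat w(-\ell)})$ evolves by the matrix
\begin{equation}\label{eq:matrix}
 A_E=\iu\begin{pmatrix}1-E&1\\-1&E-1\end{pmatrix},\qquad A_E^2=E(2-E).
\end{equation}
In particular, $e^{tA_E}$ is bounded uniformly for $t\in\R$ and $|E-1|\ge2$.
We only use unstable modes with $E$ in
\[
 I=[0.9,\,1.1],\qquad\text{so that}\qquad \lambda_E:=\sqrt{E(2-E)}\in[0.99,\,1].
\]
The equation
\begin{equation}\label{eq:rho}
 \iu\rho'+(1-E)\rho+\bar\rho=0
\end{equation}
has the real basis of solutions $\rho_E(t)=(E+\iu\lambda_E)e^{\lambda_Et}$ and
$\overline{\rho_E(-t)}$. For $q(m)\in I$ and $z\in\C$, define the \emph{seed}
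\[
 \Phi_m[z](t,x)=\rho_{q(m)}(t)\Ree(ze^{\iu m\cdot x}).
\]
These are the purely growing solutions of \eqref{eq:lin}, with $X=1$, that have
frequencies $\pm m$.

\begin{lemma}[Tube Stability]\label{lem:tube}
Let $J$ be an interval and $X\in C(J;\cA_\sigma)$. Suppose that
\[
 \sup_J\|X-\gamma\|_\sigma+\int_J\|X-\gamma\|_\sigma\,dt\le K
\]
for a piecewise constant function $\gamma(t)$ of modulus one. Then the following
hold for $t'\le t$ in $J$, with $C$ depending only on $K$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The propagator of \eqref{eq:lin} satisfies
$\|\mathcal U_X(t,t')\|_{\cA_\sigma\to\cA_\sigma}\le Ce^{t-t'}$.
\item Let $X$ satisfy \eqref{eq:v} with right-hand side $F$, and let $v$ solve
\eqref{eq:v}. If the supremum and the integral of $d=\|v-X\|_\sigma$ over $[t',t]$
are at most $1$, then
\[
 d(t)\le Ce^{t-t'}d(t')+C\int_{t'}^te^{t-s}\|F(s)\|_\sigma\,ds .
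\]
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:tube}]
The first term of \eqref{eq:lin} generates isometries, and
$\|\cV_X\|\le1+C\|X-\gamma\|_\sigma$. Gronwall's inequality gives (i). The equation
for $w=v-X$ contains in addition the source $\iu F$ and the term
\begin{equation}\label{eq:N}
 \mathcal N_X(w)=\iu\bigl(2X|w|^2+\bar Xw^2+|w|^2w\bigr).
\end{equation}
This term adds at most $Cd$ to the Gronwall coefficient, which proves (ii).
\end{proof}

\section{Akhmediev Breathers and Their Embedding}\label{sec:breathers}

We first collect the properties of the 1D breathers in a form that is uniform in
the wavenumbers; see Lemma~\ref{lem:breather}. We then place them on lattice
vectors close to the null cone; see Definition~\ref{def:adm}.

\subsection{Breathers of Arbitrary Order}
Consider
\begin{equation}\label{eq:1d}
 \iu v_t+v_{yy}+(|v|^2-1)v=0,\qquad y\in\R .
\end{equation}
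For $0<h<1$, put $k^2=2(1-h^2)$, $\lambda=\sqrt2\,kh$, $\ch=\cosh\lambda t$ and
$\sh=\sinh\lambda t$. The \emph{Akhmediev breather} \cite{AEK87} is the solution
\begin{equation}\label{eq:AB}
 v_{\mathrm{AB}}=1-\frac{Z}{\ch-h\cos ky},\qquad Z=k^2\ch+\iu\lambda\sh .
\end{equation}
With $R=\sqrt{\ch^2-h^2}$, we have $|Z|^2=2k^2R^2$ and
\begin{equation}\label{eq:poisson}
 \frac1{\ch-h\cos ky}=\frac1R\sum_{j\in\Z}\Bigl(\frac h{\ch+R}\Bigr)^{|j|}e^{\iu jky},
 \qquad \Bigl\langle\frac1{(\ch-h\cos ky)^2}\Bigr\rangle=\frac{\ch}{R^3}.
\end{equation}

Higher order breathers and their peak heights are classical \cite{IRS88,CANB16}.
We include the derivation because we need uniform analytic bounds. Let
$\mathcal K_N$ be the set of $k\in(0,\infty)^N$ whose components are distinct and
have squares in the interior of $I$.

\begin{lemma}[Properties of the Breathers]\label{lem:breather}
For $k\in\mathcal K_N$ there is a function $G_k$ on $\R\times\T^N$ such that
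$G_k(t,ky)$ solves \eqref{eq:1d}, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Locally in $k$, there is $\kappa>0$ such that $G_k$ and $\partial_tG_k$ are
bounded and continuous in $(t,k)$ for the norm
$\sum_{l\in\Z^N}e^{3\kappa|l|_1}|\widehat G(l)|$.
\item In this norm, locally uniformly in $k$,
\begin{align*}
 G_k&=1+\mathcal O(e^{-0.9t}),&&t\ge0,\\
 G_k&=\gamma_k\Bigl(1+\sum_{j=1}^N\rho_{k_j^2}(t)\Ree(z_je^{\iu\theta_j})\Bigr)
      +\mathcal O(e^{1.8t}),&&t\le0,
\end{align*}
where $|\gamma_k|=1$, and $\gamma_k$ and $z_j\in\C$ are continuous in $k$.
\item $|G_k(0,0)|\ge1+N$.
\item If $N=1$, then $G_k(t,ky)$ is a constant multiple of \eqref{eq:AB}.
Moreover, $|G_k|\le2.5$ and $|\widehat G_k(0,\pm1)|\ge0.56$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:breather}]
\textbf{Step 1. Darboux Transformations.}
Equation \eqref{eq:1d} is the compatibility condition for
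\begin{equation}\label{eq:lax}
 \sqrt2\,\psi_y=U\psi,\qquad
 \psi_t=\iu\zeta U\psi+\tfrac\iu2\Sigma\bigl(\sqrt2\,U_y+|v|^2-1\bigr)\psi,
\end{equation}
where $U=\left(\begin{smallmatrix}\zeta&v\\-\bar v&-\zeta\end{smallmatrix}\right)$
and $\Sigma=\operatorname{diag}(1,-1)$. We use the Darboux transformation
\cite{MS91} in the following form. Let $\psi\neq0$ solve \eqref{eq:lax} at a real
value $\zeta_1$, and let $P$ be the orthogonal projection onto $\C\psi$. Then
$v+4\zeta_1P_{12}$ solves \eqref{eq:1d}. The matrix $\zeta+\zeta_1-2\zeta_1P$ maps
solutions of \eqref{eq:lax} for $v$ to solutions for this new potential.

Take $v=1$ and $\zeta_j=(1-k_j^2/2)^{1/2}\in(0.67,0.75)$. At $\zeta=\zeta_j$, the
matrix $U$ has eigenvalues $\pm\iu k_j/\sqrt2$. Choose corresponding eigenvectors
$p_j^\pm$ with $p_j^++p_j^-=(1,1)$. For each $\beta_j\in\C\cup\{\infty\}$, some
solution of \eqref{eq:lax} spans the line
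\begin{equation}\label{eq:lines}
 L_j=\C(p_j^++\eta_jp_j^-),\qquad
 \eta_j=\beta_j\exp(\lambda_{k_j^2}t-\iu k_jy).
\end{equation}
For arbitrary $\eta\in(\C\cup\{\infty\})^N$, let $P^{(j)}$ be the orthogonal
projection onto
\[
 M_{j-1}(\zeta_j)\cdots M_1(\zeta_j)L_j,\qquad
 M_i(\zeta)=\zeta+\zeta_i-2\zeta_iP^{(i)} .
\]
For $i<j$, the matrix $M_i(\zeta_j)$ has eigenvalues $\zeta_j\pm\zeta_i\ne0$. Hence
\[
 F_k(\eta)=1+4\sum_{j=1}^N\zeta_jP^{(j)}_{12}
\]
is real analytic in $k$ and in $\eta$, on the whole product of Riemann spheres.
Substituting \eqref{eq:lines} into $F_k$ gives a solution of \eqref{eq:1d} for
every $\beta$.

\medskip\noindent\textbf{Step 2. Asymptotics.}
If all $\beta_j$ equal $0$, or all equal $\infty$, the matrices $M_i$ are constant
in $(t,y)$. The new matrix $U$ is then conjugate to the old one for generic $\zeta$.
Since $\det U=|v|^2-\zeta^2$, we get $|F_k(0)|=|F_k(\infty)|=1$. Define
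\[
 G_k(t,\theta)=\frac{F_k\bigl((e^{\lambda_{k_j^2}t-\iu\theta_j})_{j}\bigr)}{F_k(\infty)} .
\]
Rotations and dilations act real analytically on the compact product of spheres.
Therefore $G_k$ and $\partial_tG_k$ extend boundedly to a complex strip in $\theta$,
uniformly in $t$ and locally uniformly in $k$. This gives (i).

For (ii), use the convergent Taylor series of $F_k$ in $(\eta,\bar\eta)$ at $0$, and
in the reciprocal variables at $\infty$. Differentiation in $\beta_j$ at $\beta=0$
shows that the first order term in $\eta_j,\bar\eta_j$, divided by $F_k(0)$, solves
the linearization of \eqref{eq:1d} at $1$. It grows like $e^{\lambda_{k_j^2}t}$, so
it has the stated form.

\medskip\noindent\textbf{Step 3. Focusing.}
At $(t,\theta)=(0,0)$, every $L_j$ equals $\C(1,1)$, and each $M_i$ preserves this
line. Thus $F_k=1+2\sum_j\zeta_j$, which proves (iii).

For $N=1$, put $h=\zeta_1$ and $\chi=(ky+\iu\lambda t)/2$. The solution of
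\eqref{eq:lax} with $\psi(0,0)=(1,1)$ has components
$\cos\chi\pm\sqrt{(1+h)/(1-h)}\sin\chi$. Substitution gives
$1+4hP_{12}=-v_{\mathrm{AB}}$. Since $|P_{12}|\le1/2$, we have $|G_k|\le2.5$.
Finally, \eqref{eq:poisson} gives
$|\widehat G_k(0,\pm1)|=\lambda/(1+k/\sqrt2)\ge0.99/1.75>0.56$.
\end{proof}

\subsection{Embedding along Almost Null Directions}

\begin{definition}[Admissible Sequence]\label{def:adm}
Let $k\in\mathcal K_N$ have rationally independent components. An \emph{admissible
sequence with limit $k$} is a sequence of vectors $n\in\N^2$, together with
$k(n)\in\mathcal K_N$, such that $q(n)$ is positive and bounded and
\[
 |n|\to\infty,\qquad \frac{n_1}{n_2}\to\alpha,\qquad
 k(n)\to k,\qquad \frac{k(n)}{\sqrt{q(n)}}\in\N^N .
\]
Its \emph{modes} are the lattice vectors $\ell_j(n)=k_j(n)n/\sqrt{q(n)}$, and its
\emph{embedded breathers} are
\[
 \Gamma_n(t,x)=G_{k(n)}\bigl(t,\ell_1(n)\cdot x,\dots,\ell_N(n)\cdot x\bigr).
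\]
With $\kappa$ given by Lemma~\ref{lem:breather} near $k$, set
\[
 \nu=\frac{|n|}{\sqrt{q(n)}}\longrightarrow\infty,\qquad \sigma=\frac\kappa\nu .
\]
\end{definition}

From now on, limits in $n$ are taken along an admissible sequence, $n$ is large,
and implicit constants do not depend on $n$.

Since $q(n/\sqrt{q(n)})=1$, the function $\Gamma_n$ solves \eqref{eq:v}. Its
frequencies lie in $\Z n$. Its modes satisfy $q(\ell_j(n))=k_j(n)^2\in I$ and
$0.9\nu\le|\ell_j(n)|\le1.1\nu$. By Lemma~\ref{lem:breather}, $\Gamma_n$ and
$\partial_t\Gamma_n$ are uniformly bounded in $\cA_{2\sigma}$. In that space, with
$\gamma_n=\gamma_{k(n)}$,
\begin{equation}\label{eq:Gamma}
\begin{aligned}
 \Gamma_n&=1+\mathcal O(e^{-0.9t}),&&t\ge0,\\
 \Gamma_n&=\gamma_n\Bigl(1+\sum_j\Phi_{\ell_j(n)}[z_j]\Bigr)+\mathcal O(e^{1.8t}),&&t\le0 .
\end{aligned}
\end{equation}
For each $l\in\Z^N\setminus\{0\}$, rational independence gives $l\cdot k(n)\ne0$
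for large $n$. Consequently, locally uniformly in $t$,
\begin{equation}\label{eq:means}
 \langle\Gamma_n^2\rangle\to\langle G_k^2\rangle,\qquad
 \langle|\Gamma_n|^2\rangle\to\langle|G_k|^2\rangle,
\end{equation}
where the means on the right are over $\T^N$.

\section{Transmission of a Seed through a Breather}\label{sec:trans}

A seed of fixed frequency feels only the spatial means of $\Gamma_n^2$ and
$|\Gamma_n|^2$ when $n$ is large. We first study the resulting averaged equation;
see Lemma~\ref{lem:zeros}. We then justify it in Proposition~\ref{prop:trans}, and
treat the degenerate Pell case in Proposition~\ref{prop:pell}.

\subsection{The Averaged Equation}
For $k\in\mathcal K_N$ and $E\in I$, consider
\begin{equation}\label{eq:avg}
 \iu\rho'+\bigl(2\langle|G_k|^2\rangle-1-E\bigr)\rho+\langle G_k^2\rangle\bar\rho=0 .
\end{equation}
As in Lemma~\ref{lem:tube}, its forward propagator is $\mathcal O(e^{t-t'})$. The
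function $\gamma_k\rho_E$ solves \eqref{eq:avg} up to $\mathcal O(e^{1.8t})$ for
$t\le0$. Duhamel's formula from $-\infty$ therefore gives a unique solution with
\begin{equation}\label{eq:jost}
 \rho=\gamma_k\rho_E+\mathcal O(e^{1.8t}),\qquad t\to-\infty .
\end{equation}
For $t\ge0$ we have $\rho=\mathcal O(e^t)$, so $\rho$ solves \eqref{eq:rho} with a
source $\mathcal O(e^{0.1t})$. Variation of constants gives a real number
$\tau_k(E)$ such that
\[
 \rho=\tau_k(E)\rho_E+\mathcal O(e^{0.1t}),\qquad t\to+\infty .
\]

\begin{lemma}[Zeros of the Transmission Coefficient]\label{lem:zeros}
The function $\tau_k$ has finitely many zeros in $I$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:zeros}]
If $\tau_k(E)=0$, the source above is $\mathcal O(e^{-0.8t})$, and then so is
$\rho$. Hence $(\rho,\bar\rho)$ is an $L^2$ eigenfunction, with eigenvalue $E$, of
the self-adjoint Dirac operator
\[
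 \begin{pmatrix}\iu\partial_t&\langle G_k^2\rangle\\[2pt]
 \overline{\langle G_k^2\rangle}&-\iu\partial_t\end{pmatrix}
 +2\langle|G_k|^2\rangle-1 .
\]
Its essential spectrum is the union of the spectra of its constant coefficient
limits at $\pm\infty$. Their symbols have eigenvalues $1\pm\sqrt{1+\xi^2}$, so this
set is $\R\setminus(0,2)$. Only finitely many eigenvalues lie in the compact set
$I\subset(0,2)$.
\end{proof}

\subsection{The Transmission Map}

\begin{proposition}[Transmission]\label{prop:trans}
Fix an admissible sequence with limit $k$, and fix $m\in\Z^2$ with $q(m)\in I$.
For large $n$ there is a real linear map $T_{n,m}:\C\to\C$ with the following
property. For each $z\in\C$, equation \eqref{eq:lin} with $X=\Gamma_n$ has a
solution $w=w_m[z]$ such that
\begin{align}
 \|w-\gamma_n\Phi_m[z]\|_\sigma&\lesssim|z|\,e^{1.8t},&&t\le0,\label{eq:past}\\
 \|w-\Phi_m[T_{n,m}z]\|_\sigma&\lesssim|z|\,(e^{0.1t}+e^{t-c\nu}),&&t\ge0,\label{eq:future}
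\end{align}
where $c>0$ is independent of $n$. Moreover, $T_{n,m}\to\tau_k(q(m))\operatorname{Id}$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:trans}]
The construction is real linear in $z$, so we take $|z|=1$.

\medskip\noindent\textbf{Step 1. Construction.}
By \eqref{eq:Gamma}, $\gamma_n\Phi_m[z]$ solves \eqref{eq:lin} for $t\le0$ up to an
error $\mathcal O(e^{1.8t})$ in $\cA_{2\sigma}$. Lemma~\ref{lem:tube}(i) and
Duhamel's formula from $-\infty$ give a solution $w$ satisfying \eqref{eq:past} in
$\cA_{2\sigma}$. The same lemma gives $\|w\|_{2\sigma}\lesssim e^t$ for $t\ge0$.
The frequencies of $w$ lie in $\pm m+\Z n$. These two cosets are distinct, because
the direction of $n$ tends to a null direction of $q$, while $q(m)\neq0$.

\medskip\noindent\textbf{Step 2. Frequency Decomposition.}
Let $B=a^{-2}(m_1n_1-\alpha^2m_2n_2)$, so that
\[
 q(\pm m+jn)=q(m)\pm2jB+j^2q(n).
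\]
We have $B=a^{-2}\alpha n_2(m_1-\alpha m_2+o(1))$ and $m_1\ne\alpha m_2$. Hence
$|B|\asymp|n|$. Write $w=w^0+w^1+w^2$ according to the three ranges
\[
 j=0,\qquad 0<|j|\le|B|/q(n),\qquad |j|>|B|/q(n).
\]
Every frequency $\ell$ of $w^1$ satisfies
\begin{equation}\label{eq:nonres}
 |q(\ell)-1|\ge|B|/2\ge2 .
\end{equation}
Every frequency of $w^2$ satisfies $|\ell|\gtrsim|n|^2/q(n)=\nu^2$. Since
$\sigma=\kappa/\nu$, it follows that
\begin{equation}\label{eq:far}
 \|w^2\|_\sigma\le e^{-c\nu}\|w\|_{2\sigma}.
\end{equation}

\medskip\noindent\textbf{Step 3. Positive Times.}
For $t\ge0$, the function $w$ solves \eqref{eq:lin} with $X=1$ and with the source
$g=(\cV_{\Gamma_n}-\cV_1)w$. This source satisfies $\|g\|_\sigma\lesssim e^{0.1t}$.
By \eqref{eq:matrix} and \eqref{eq:nonres}, $\|w^1\|_\sigma\lesssim e^{0.1t}$.

On the frequencies $\pm m$, the constant coefficient flow has exponents
$\pm\lambda$, where $\lambda=\lambda_{q(m)}$. Let $\Pi$ project onto these
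frequencies and then onto the growing subspace. Define $T_{n,m}$ by
\begin{equation}\label{eq:T}
 \Phi_m[T_{n,m}z](0)=\Pi w(0)+\int_0^\infty e^{-\lambda s}\,\Pi g(s)\,ds .
\end{equation}
Variation of constants gives
\begin{equation}\label{eq:w0}
 w^0=\Phi_m[T_{n,m}z]+\mathcal O(e^{0.1t}).
\end{equation}
Together with \eqref{eq:far}, these bounds prove \eqref{eq:future}.

\medskip\noindent\textbf{Step 4. Averaging.}
Fix $L>0$. By the equation, $\partial_tw^0$ is bounded on $[-L,L]$ uniformly in $n$.
Hence $\cV_{\Gamma_n}w^0$ is bounded in $C^1([-L,L];\cA_0)$. In the Duhamel formula
for $w^1$ with the group $e^{\iu t(1-q(D))}$, integrate this term by parts. By
\eqref{eq:nonres}, it contributes $\mathcal O_L(|B|^{-1})$. The term containing
$w^2$ tends to zero by \eqref{eq:far}. Also $\|w^1(-L)\|_0\lesssim e^{-1.8L}$ by
\eqref{eq:past}. Gronwall's inequality, as in Lemma~\ref{lem:tube}, now gives
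\[
 \|w^1(t)\|_0\le Ce^{t-0.8L}+o(1),\qquad |t|\le L,
\]
with $C$ independent of $L$. Let $n\to\infty$ and then $L\to\infty$. We find that
$w-w^0\to0$ in $\cA_0$, locally uniformly in $t$.

The part of $\cV_{\Gamma_n}w^0$ with frequencies $\pm m$ involves only the means in
\eqref{eq:means}. Thus every locally uniform limit point of $w^0$ solves
\eqref{eq:avg}, with $E=q(m)$, at each $x$. By \eqref{eq:past}, the uniqueness in
\eqref{eq:jost} and the Arzel\`a--Ascoli theorem,
\begin{equation}\label{eq:wlimit}
 w\longrightarrow\rho(t)\Ree(ze^{\iu m\cdot x})
 \quad\text{in }\cA_0\text{, locally uniformly in }t .
\end{equation}
Dominated convergence in \eqref{eq:T} yields $T_{n,m}z\to\tau_k(q(m))z$.
\end{proof}

\subsection{The Pell Case}
If $\alpha^2$ is rational, the values of $q$ form a discrete set. An infinite chain
then forces a seed to cross a breather with the same value of $q$. Step~1 below
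shows that $\tau_k(k^2)=0$, so we have to go beyond the averaged equation.

\begin{proposition}[Degenerate Transmission]\label{prop:pell}
For all but finitely many $k\in\mathcal K_1$, the following holds. If an admissible
sequence has $q(n)=k^2$ and $k(n)=k$ for all $n$, and if $q(m)=k^2$, then $T_{n,m}$
is invertible for large $n$ and $\|T_{n,m}^{-1}\|\lesssim\nu^2$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:pell}]
We use the notation of \eqref{eq:AB}, at first for all $0<h<1$. On functions of
$(t,y)$ with period $2\pi/k$ in $y$, define
\[
 \cD f=\iu f_t+f_{yy}+(2|v_{\mathrm{AB}}|^2-1-k^2)f+v_{\mathrm{AB}}^2\bar f .
\]
This operator is symmetric for $\int(\cdot,\cdot)\,dt$ and preserves parity in $y$.
Let $\partial_y^{-1}$ denote the primitive of mean zero.

\medskip\noindent\textbf{Step 1. A Bound State of the Averaged Equation.}
By \eqref{eq:poisson},
\[
 \langle|v_{\mathrm{AB}}|^2\rangle=1,\qquad
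 \langle v_{\mathrm{AB}}^2\rangle=1-\frac{2Z}R+\frac{Z^2\ch}{R^3}.
\]
Put $\varphi(t)=Z/(\ch+R)^2$. Using $(\ch+R)'=\lambda\sh(\ch+R)/R$ and
$|Z|^2=2k^2R^2$, we compute
\begin{align*}
 (\ch+R)^2\langle\cD\varphi\rangle
 &=\iu Z'+(1-k^2)Z+\bar Z-4k^2R+\frac{2Z}{R}(k^2\ch-\iu\lambda\sh)\\
 &=\iu Z'+(1-k^2)Z+\bar Z=0 .
\end{align*}
Thus $\varphi$ solves the averaged equation and is $\mathcal O(e^{-\lambda|t|})$.
It also follows that $\cD\varphi$ is the nonconstant part, in $y$, of
$2|v_{\mathrm{AB}}|^2\varphi+v_{\mathrm{AB}}^2\bar\varphi$. Define
\[
 H=\partial_y^{-1}\cD\varphi,\qquad
 \mathcal J(h)=\lambda\int_\R(\cD H,H)\,dt .
\]
The function $H$ is odd in $y$. It is $\mathcal O(\ch^{-2})$, as are its derivatives.

\medskip\noindent\textbf{Step 2. Nonvanishing of $\mathcal J$.}
Use $\lambda t$ and $ky$ as variables. Before averaging in $y$, the integrand of
$\mathcal J$ is $\ch^{-4}$ times a real analytic function of
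$(h,1/\ch,\sh/\ch,ky)$, including at $1/\ch=0$. The last three arguments range over
a compact set. Hence $\mathcal J$ is real analytic on $(0,1)$.

As $h\to0$, we have $k^2=2+\mathcal O(h^2)$, $\lambda=\mathcal O(h)$ and
$Z/\ch=2+\mathcal O(h)$. Therefore
\[
 v_{\mathrm{AB}}=1-\frac Z\ch-\frac{2h\cos ky}{\ch}+\mathcal O\Bigl(\frac{h^2}\ch\Bigr),
 \qquad \varphi=\frac{1+\mathcal O(h)}{2\ch},
\]
and these expansions can be differentiated in $\lambda t$ and $ky$. They give
\[
 H=\frac{6h\sin ky}{k\,\ch^2}+\mathcal O\Bigl(\frac{h^2}{\ch^2}\Bigr),\qquad
 \cD H=(2-2k^2)H+\mathcal O\Bigl(\frac{h^2}{\ch^2}\Bigr).
\]
Since $\int_\R\cosh^{-4}s\,ds=4/3$, we obtain $\mathcal J(h)=-24h^2+\mathcal O(h^3)$.
So $\mathcal J$ has only finitely many zeros with $k^2\in I$. We exclude them.

\medskip\noindent\textbf{Step 3. An Approximate Bound State.}
Multiply $v_{\mathrm{AB}}$, $\varphi$ and $H$ by the unimodular constant that makes
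$v_{\mathrm{AB}}=\Gamma_n$ for $y=n\cdot x/k$. This does not change $\mathcal J$.
Fix $|z|=1$, and put $\theta=m\cdot x+\arg z$ and $b=B/k$, with $B$ as in
Proposition~\ref{prop:trans}. Then $|b|\asymp\nu$. Equation \eqref{eq:lin} reads
$\mathcal Ew=0$, where
\[
 \mathcal Ew=\iu w_t-q(D)w+(2|\Gamma_n|^2-1)w+\Gamma_n^2\bar w .
\]
For functions $f,g$ of $(t,y)$,
\[
 \mathcal E(f\cos\theta+g\sin\theta)
 =(\cD f+2bg_y)\cos\theta+(\cD g-2bf_y)\sin\theta .
\]
The odd function $\cD H$ has mean zero, so we may define
\[
 \Psi=\Bigl(\varphi-\frac{\partial_y^{-1}\cD H}{4b^2}\Bigr)\cos\theta-\frac H{2b}\sin\theta .
\]
Substitution gives $\mathcal E\Psi=-(2b)^{-2}(\cD\partial_y^{-1}\cD H)\cos\theta$.

\medskip\noindent\textbf{Step 4. Pairing with the Seed.}
Let $w=w_m[z]$. The operator $\mathcal E-\iu\partial_t$ is symmetric, and so
\[
 \frac d{dt}(\iu\Psi,w)=(\mathcal E\Psi,w).
\]
The pairing $(\iu\Psi,w)$ tends to zero as $t\to-\infty$. As $t\to+\infty$, the
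decaying solution $\varphi$ is asymptotic to a nonzero real multiple of
$\overline{\rho_{k^2}(-t)}$, and
\[
 \bigl(\iu\,\overline{\rho_{k^2}(-t)},\rho_{k^2}(t)\bigr)=2\lambda k^2\ne0 .
\]
The other terms of $\Psi$ are $\mathcal O(e^{-2\lambda t})$, while
$w=\mathcal O(e^t)$. By \eqref{eq:w0}, there is a constant $c_1\ne0$, depending only
on $k$, such that
\[
 c_1b^2\Ree(\bar z\,T_{n,m}z)
 =\int_\R\bigl((\cD\partial_y^{-1}\cD H)\cos\theta,\,w\bigr)\,dt .
\]
Since $\varphi$ decays at $-\infty$, the function $\rho$ in \eqref{eq:wlimit} equals
$c_2\varphi$ for a real $c_2\ne0$. By dominated convergence, the right-hand side
tends to
\[
 \frac{c_2}2\int_\R(\cD\partial_y^{-1}\cD H,\varphi)\,dt
 =\frac{c_2}2\int_\R(\partial_y^{-1}\cD H,H_y)\,dt
 =-\frac{c_2\,\mathcal J(h)}{2\lambda}\ne0 .
\]
The left-hand side is a quadratic form in $z$, so the convergence is uniform for
$|z|=1$. Hence $|T_{n,m}z|\gtrsim\nu^{-2}$.
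\end{proof}

\section{An Infinite Chain of Breathers}\label{sec:chain}

We now insert one breather in the remote past of a given solution, changing the
later part of that solution very little; see Proposition~\ref{prop:insert}.
Iteration gives the chain in Proposition~\ref{prop:chain}.

\subsection{Insertion of One Breather}

\begin{definition}[Finitely Seeded Solution]
Let $\mathcal M\subset q^{-1}(I)$ be a finite subset of $\Z^2$. A solution
$V\in C((-\infty,0];\cA_{\sigma_0})$ of \eqref{eq:v}, with $\sigma_0>0$, is
\emph{seeded by $\mathcal M$} if
\[
 V=\gamma\Bigl(1+\sum_{m\in\mathcal M}\Phi_m[z_m]\Bigr)+\mathcal O(e^{1.8t})
 \quad\text{in }\cA_{\sigma_0}
\]
for some $z_m\in\C$ and some constant $\gamma$ of modulus one.
\end{definition}

\begin{proposition}[Insertion]\label{prop:insert}
Let $V$ be seeded by $\mathcal M$, with constant $\gamma$. Take an admissible
sequence such that, for large $n$,
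\begin{equation}\label{eq:inv}
 \|T_{n,m}^{-1}\|\lesssim\nu^2
\end{equation}
for every $m\in\mathcal M$. Fix $r\ge0$ and put
\begin{equation}\label{eq:Delta}
 \Delta=3(r+5)\log\nu .
\end{equation}
For large $n$ there is a solution $V'$, seeded by
$\mathcal M\cup\{\ell_1(n),\dots,\ell_N(n)\}$, such that
\[
 \sup_{t\le-\Delta/2}|V'(t)-\gamma\Gamma_n(t+\Delta)|_r
 +\sup_{-\Delta/2\le t\le0}|V'(t)-V(t)|_r
 +|\Gamma_n(\Delta/2)-1|_r\lesssim\nu^{-1}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:insert}]
By phase invariance we may take $\gamma=1$. All norms are those of $\cA_\sigma$,
where $\sigma=\kappa/\nu\le\sigma_0$. Constants may depend on $V$ and $r$.

\medskip\noindent\textbf{Step 1. Preparation of the Seeds.}
Set $X(t)=\Gamma_n(t+\Delta)$ and
\[
 W(t)=\sum_{m\in\mathcal M}
 w_m\bigl[e^{-\lambda_{q(m)}\Delta}\,T_{n,m}^{-1}z_m\bigr](t+\Delta).
\]
Then $W$ solves the linearized equation at $X$. For large $n$ we have
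$\Delta\le c\nu$. Thus \eqref{eq:future} and \eqref{eq:inv} give
\begin{equation}\label{eq:Wmatch}
 \Bigl\|W-\sum_{m\in\mathcal M}\Phi_m[z_m]\Bigr\|
 \lesssim\nu^2e^{-0.9\Delta}e^{0.1(t+\Delta)},\qquad -\Delta\le t\le0 .
\end{equation}
Combining this with \eqref{eq:past}, we obtain
\begin{equation}\label{eq:Wsize}
 \|W(t)\|\lesssim\nu^2e^{0.9t},\qquad t\le0 .
\end{equation}

\medskip\noindent\textbf{Step 2. The Solution up to Time $-\Delta/2$.}
We look for $V'=X+W+S$, where
\[
 S(t)=\int_{-\infty}^t\mathcal U_X(t,s)\,\mathcal N_X(W+S)(s)\,ds
\]
and $\mathcal N_X$ is given by \eqref{eq:N}. Use the norm
$\sup_{t\le-\Delta/2}e^{-1.8t}\|S(t)\|$. Note that
$\int_{-\infty}^te^{t-s}e^{1.8s}\,ds=1.25\,e^{1.8t}$. By Lemma~\ref{lem:tube}(i) and
\eqref{eq:Wsize}, for large $n$ the right-hand side preserves a ball of radius
$C\nu^4$. Its Lipschitz constant there is $\mathcal O(\nu^2e^{-0.45\Delta})=o(1)$.
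The fixed point satisfies
\begin{equation}\label{eq:early}
 \|S(t)\|\lesssim\nu^4e^{1.8t},\qquad
 \|V'-X\|\lesssim\nu^2e^{-0.45\Delta},\qquad t\le-\Delta/2 .
\end{equation}
For fixed $n$, the expansions \eqref{eq:Gamma} and \eqref{eq:past} show that $V'$
has the required form as $t\to-\infty$, with constant $\gamma_n$.

\medskip\noindent\textbf{Step 3. Continuation to Time Zero.}
On $[-\Delta/2,0]$, compare $V'$ with $Y=V+X-1$. There,
\[
 \|V-1\|\lesssim e^{0.9t},\qquad \|X-1\|\lesssim e^{-0.9(t+\Delta)} .
\]
So $Y$ satisfies the hypothesis of Lemma~\ref{lem:tube}, uniformly in $n$. Since
$V$, $X$ and $1$ all solve \eqref{eq:v}, the residual of $Y$ is
\[
 \mathcal O(\|V-1\|\,\|X-1\|)=\mathcal O(e^{-0.9\Delta}).
\]
At $t=-\Delta/2$, the bounds \eqref{eq:Wmatch} and \eqref{eq:early} and the
expansion of $V$ give
\[
 \|V'-Y\|=\|W+S-(V-1)\|\lesssim\nu^4e^{-0.85\Delta}.
\]
As long as its smallness assumptions hold, Lemma~\ref{lem:tube}(ii) yields
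\[
 \|V'-Y\|\lesssim\nu^4e^{-0.35\Delta}e^t .
\]
Both the supremum and the integral of this bound over $t\le0$ tend to zero. By
continuity, the assumptions persist and $V'$ extends to $t=0$. Thus
$\|V'-V\|\lesssim\nu^4e^{-0.35\Delta}$ on $[-\Delta/2,0]$.

\medskip\noindent\textbf{Step 4. Smooth Norms.}
By \eqref{eq:norms}, \eqref{eq:Gamma}, \eqref{eq:early} and Step~3, each of the three
quantities in the statement is $\mathcal O(\nu^{r+4}e^{-0.35\Delta})$. By
\eqref{eq:Delta}, this is $\mathcal O(\nu^{-1})$.
\end{proof}

\subsection{Passage to the Limit}
Call a family of admissible sequences \emph{compatible} if \eqref{eq:inv} holds along
each of them, for every fixed $m$ that is a mode of any of them. The constant in
\eqref{eq:inv} may depend on $m$ and on the sequence.

\begin{proposition}[Breather Chain]\label{prop:chain}
Let $\mathcal S_1,\mathcal S_2,\dots$ belong to a compatible family, with repetitions
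allowed. Let $0\le r_1\le r_2\le\cdots$ and $\varepsilon>0$. One can choose an
embedded breather $\Gamma^{(j)}$ from each $\mathcal S_j$, with parameter $\nu_j$
above any prescribed threshold, so that the following holds. The numbers
$\Delta_j=3(r_j+5)\log\nu_j$ satisfy $\Delta_{j+1}\ge2\Delta_j>0$. There is a solution
$V$ of \eqref{eq:v} on $(-\infty,0]$, continuous in every norm $|\cdot|_{r_j}$, with
$|V(t)-1|_{r_1}\le\varepsilon$ on $[-\Delta_1/2,0]$ and
\begin{gather}
 |V(t)-\gamma^{(j)}\Gamma^{(j)}(t+\Delta_j)|_{r_j}\le2^{1-j}\varepsilon,
 \qquad -\Delta_{j+1}/2\le t\le-\Delta_j/2,\label{eq:shadow}\\
 |V(-\Delta_j/2)-\gamma^{(j)}|_{r_j}\le2^{2-j}\varepsilon .\label{eq:return}
\end{gather}
Here the $\gamma^{(j)}$ are constants of modulus one.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Start with $V_0=1$, which is seeded by the empty set. Given $V_{j-1}$, with constant
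$\gamma^{(j)}$, apply Proposition~\ref{prop:insert} with $\mathcal S_j$ and $r=r_j$ to
obtain $V_j$. Compatibility gives \eqref{eq:inv} at each step. Take $n$ so large that
the sum of the three errors is at most $2^{-j}\varepsilon$ and that the conditions on
$\nu_j$ and $\Delta_j$ hold.

Since $\Delta_j\to\infty$, the $V_j$ converge in each norm $|\cdot|_{r_i}$, uniformly
on compact time intervals. The limit $V$ solves \eqref{eq:v}. On
$[-\Delta_{j+1}/2,0]$ we have
\[
 |V-V_j|_{r_{j+1}}\le\sum_{i>j}2^{-i}\varepsilon=2^{-j}\varepsilon .
\]
For $j=0$ this is the first assertion. For $j\ge1$, adding the errors of step $j$
gives \eqref{eq:shadow} and \eqref{eq:return}.
\end{proof}

\section{Growth of Sobolev Norms and of the Amplitude}\label{sec:main}

It remains to find compatible families. We obtain them from the continued fraction
of $\alpha$ in Lemma~\ref{lem:arith}, and then deduce Theorems~\ref{thm:growth}
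and~\ref{thm:rogue}.

\subsection{Construction of the Lattice Vectors}
Write $\alpha=[\mathsf a_0;\mathsf a_1,\mathsf a_2,\dots]$ and consider the condition
\begin{equation}\label{eq:cf}
 \sup_i\mathsf a_{2i}=\infty .
\end{equation}
It holds for almost every $\alpha$. Indeed, whatever the earlier partial quotients
are, the next one is at least $L$ on a set of relative measure at least $c/L$; see
\cite{Khi64}.

\begin{lemma}[Compatible Families]\label{lem:arith}
Let $\alpha$ be irrational.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For some $a>0$, there is a compatible family consisting of one sequence with
$N=1$.
\item If \eqref{eq:cf} holds, then for all but countably many $a>0$ there is a
compatible family containing a sequence for every $N\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:arith}]
Let $n_1/n_2$ be the convergent of odd index $i$. Then
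$0<n_1-\alpha n_2<(\mathsf a_{i+1}n_2)^{-1}$, and hence
\[
 0<Q(n)=(n_1-\alpha n_2)(n_1+\alpha n_2)<\frac{2\alpha+1}{\mathsf a_{i+1}} .
\]
Pass to a subsequence along which $Q(n)\to Q_\infty\ge0$. Under \eqref{eq:cf}, choose
it so that $Q_\infty=0$. After a further extraction, one of three cases occurs. In each
case we discard finitely many terms when necessary.

\medskip\noindent\emph{Small Values: $Q_\infty=0$.}
For each $N$, fix $k^{(N)}\in\mathcal K_N$ with rationally independent components.
By Lemma~\ref{lem:zeros}, the zeros of all the $\tau_{k^{(N)}}$ form a countable
subset of $I$. For all but countably many $a$, no number $Q(m)/a^2$ with $m\in\Z^2$
lies in this set. Define $k^{(N)}(n)$ by rounding each component of $k^{(N)}$ to a
multiple of $\sqrt{q(n)}$. Since $q(n)\to0$, this gives admissible sequences. By
Proposition~\ref{prop:trans}, each $T_{n,m}$ has an invertible limit. This proves (ii),
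and also (i) in the present case.

\medskip\noindent\emph{Accumulating Values: $Q_\infty>0$ and $Q(n)\ne Q_\infty$.}
Take $a^2=Q_\infty$ and $k(n)=\sqrt{q(n)}\to1$. The modes are the vectors $n$
themselves. By Lemma~\ref{lem:zeros}, $\tau_1$ has no zero in a punctured neighborhood
of $1$. We may therefore assume that $\tau_1(q(m))\ne0$ for every term $m$ of the
sequence. Proposition~\ref{prop:trans} gives compatibility.

\medskip\noindent\emph{The Pell Case: $Q(n)=Q_\infty>0$.}
Choose $k$ as in Proposition~\ref{prop:pell}, and take $a^2=Q_\infty/k^2$ and
$k(n)=k$. That proposition gives compatibility.
\end{proof}

\subsection{Almost Exponential Growth}

\begin{theorem}[Growth on Every Irrational Torus]\label{thm:growth}
For every irrational $\alpha>0$ there is $a>0$ with the following property. Let
$r\ge0$ and $0<\varepsilon\le1/20$, and let $\omega:[0,\infty)\to[0,\infty)$ satisfy
$\omega(t)=o(t)$. Then there are a solution $u\in C^\infty([0,\infty)\times\T^2)$ of
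\eqref{eq:HNLS} with mass $a^2$, times $t_j\to\infty$ and $\ell_j\in\Z^2$ with
$|\ell_j|\to\infty$, such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $|u(0)-a|_r\le\varepsilon a$.
\item $|\widehat u(t_j,\pm\ell_j)|\ge a/2$ and $|\ell_j|\ge e^{\omega(t_j)}$.
\item $u(t_j/2)-ae^{\iu\vartheta_j}\to0$ in $C^\infty(\T^2)$, for some $\vartheta_j\in\R$.
\item $|u(t,x)|\le3a$ for all $t\ge0$ and $x\in\T^2$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Take $a$ and the sequence from Lemma~\ref{lem:arith}(i). Apply
Proposition~\ref{prop:chain} with this sequence at every step and with $r_j=r+j$. Put
\[
 t_j=a^{-2}\Delta_j=3a^{-2}(r_j+5)\log\nu_j .
\]
Since $\omega(t)=o(t)$, we can require $\nu_j$ to be so large that
$\omega(t_j)\le\log(0.9\nu_j)$ and $\nu_j\ge j$. Define $u$ by \eqref{eq:reverse} with
$v=V$. It is smooth in $x$ because $r_j\to\infty$, and then in $t$ by the equation.
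Property (i) is immediate.

Let $\ell_j$ be the mode of $\Gamma^{(j)}$, so that
$|\ell_j|\ge0.9\nu_j\ge e^{\omega(t_j)}$. The time $-\Delta_j$ lies in the interval
of \eqref{eq:shadow}. Lemma~\ref{lem:breather}(iv) therefore gives
$|\widehat u(t_j,\pm\ell_j)|\ge(0.56-\varepsilon)a$, which proves (ii). The same two
results give (iv). Finally, \eqref{eq:return} gives (iii), which shows that the
conserved mass equals $a^2$.
\end{proof}

\begin{remark}[Exponential Growth at Finite Smoothness]\label{rem:finite}
Take $r_j=r$ for all $j$ in the proof above. The resulting solution is continuous in
the norm $|\cdot|_r$ and satisfies (i) and (iv). For $0<s\le r$ it obeys
\[
 \|u(t_j)\|_{H^s}\gtrsim\exp\Bigl(\frac{sa^2t_j}{3(r+5)}\Bigr).
\]
So the exponential upper bound for bounded solutions is sharp, up to the constant in
the exponent, at every finite smoothness.
\end{remark}

\subsection{Small Data and Unbounded Amplitude}

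\begin{theorem}[Rogue Waves of Unbounded Height]\label{thm:rogue}
Assume \eqref{eq:cf}. Then Theorem~\ref{thm:growth} holds for all but countably many
$a>0$. For these $a$, and for all $r,\varepsilon,\omega$ as in that theorem, there is
also a solution $u\in C^\infty([0,\infty)\times\T^2)$ of mass $a^2$ that satisfies
\textup{(i)--(iii)} and
\[
 \limsup_{t\to\infty}|u(t,0)|=\infty .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rogue}]
Use the family from Lemma~\ref{lem:arith}(ii). Its sequence with $N=1$ gives the first
assertion, by the proof of Theorem~\ref{thm:growth}. For the second, repeat that proof
with $N=1$ at odd steps and $N=j$ at each even step $j$. Property (i) is unchanged,
and the odd steps give (ii) and (iii). For even $j$, \eqref{eq:shadow} and
Lemma~\ref{lem:breather}(iii) give
\[
 |u(a^{-2}\Delta_j,0)|\ge(1+j-\varepsilon)a\ge ja .\qedhere
\]
\end{proof}

Since $r$ is arbitrary and $a$ can be arbitrarily small, Theorem~R follows.

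\end{document}
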